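\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\mX}{\mathcal X}
\newcommand{\mP}{\mathcal P}
\newcommand{\mB}{\mathcal B}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fG}{\mathfrak G}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ve}{\varepsilon}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\ddt}{\tfrac{\mathrm d}{\mathrm dt}}

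\title{Spectral gap for projective processes over the\\ 2D stochastic Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the direction $\pi_t=\zeta_t/\|\zeta_t\|$ of a solution to
\[
\partial_t\zeta=\kappa\Delta\zeta-L_u\zeta
\]
on the two-dimensional torus. Here $u$ solves the stochastic Navier--Stokes equations with non-degenerate forcing, and $\zeta$ is either a passive scalar or an infinitesimal perturbation of $u$. For every viscosity and diffusivity we prove that $(u_t,\pi_t)$ has a spectral gap. As a consequence, finite-time Lyapunov exponents satisfy a non-degenerate central limit theorem and a local large deviation principle. The top exponent is the limit of its Galerkin approximations, at a power rate, and it is real analytic in the mean force. The key step is an exponential moment for $\int\|\nabla\pi_t\|^2\ud t$, which lets us carry the theory of random matrix products over to these equations.
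\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Fix $\nu,\kappa>0$ and let $u$ be a divergence-free, mean-zero solution on $\TT^2=(\RR/2\pi\ZZ)^2$ to
\begin{equation}\label{e:sns}
\mathrm du=\big(\nu\Delta u-B(u,u)+f\big)\ud t+\mathrm dW .
\end{equation}
Here $B(u,v)$ is the Leray projection of $u\cdot\nabla v$, the force $f$ is deterministic, and $W$ is a Wiener process with a power-law spectrum. Over this flow we consider the linear equation
\begin{equation}\label{e:lin}
\partial_t\zeta=\kappa\Delta\zeta-L_u\zeta,\qquad
L_u\zeta=\begin{cases}u\cdot\nabla\zeta&\text{(PSA)},\\ B(u,\zeta)+B(\zeta,u)&\text{(LNS)}.\end{cases}
\end{equation}
In (PSA), $\zeta$ is a mean-zero passive scalar. In (LNS), it is a divergence-free, mean-zero field and $\kappa=\nu$, so that \eqref{e:lin} is the linearisation of \eqref{e:sns}. If $S_t$ is the solution operator of \eqref{e:lin}, the top Lyapunov exponent
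\[
\lambda=\lim_{t\to\infty}\frac1t\log\|S_t\|
\]
measures in the first case how fast a stirred scalar becomes uniform. In the second case its sign decides whether the flow is chaotic. In practice $\lambda$ is accessed through the finite-time exponents $\lambda_t=t^{-1}\log(\|\zeta_t\|/\|\zeta_0\|)$, and through the exponents $\lambda^N$ of Galerkin truncations. This article describes the error in both approximations. We prove that
\begin{equation}\label{e:aims}
\sqrt t\,(\lambda_t-\lambda)\Rightarrow\mathcal N(0,\sigma^2),\qquad
\PP(|\lambda_t-\lambda|>\ve)\le Ce^{-c(\ve)t},\qquad
|\lambda^N-\lambda|\le CN^{-c},
\end{equation}
with $\sigma>0$. All three statements follow from a spectral gap for the \emph{projective process}, the Markov process formed by $u_t$ and the line spanned by $\zeta_t$.

For products of random matrices this theory is classical \cite{Fu,GR,LP,Bo}. Its extension to SPDEs without a maximum principle was begun by Hairer and Rosati \cite{HR}. They obtained a spectral gap for a class of linear equations with white-in-time multiplicative noise, with fluid models as the long-term goal, and they listed the convergence of Galerkin exponents as an open problem. Hairer, Punshon-Smith, Rosati and Yi \cite{HPRY} then showed that $\lambda>-\infty$ for \eqref{e:lin}, using a Lyapunov functional that controls polynomial moments of $\|\nabla\pi_t\|$. Recently Lian, Liu and Lu \cite{LLL} for (LNS), and Punshon-Smith and Rosati \cite{PSR} for both models, proved that the projective process has only one stationary measure. These results come with no rate. The spectral gap, the central limit theorem and large deviations are posed as open questions in \cite{PSR}. We answer them, together with the question from \cite{HR}. The theorems of these four papers are not used in our proofs.

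There are two obstacles. The first is that the projective space is not compact. Dissipation makes $\|\zeta_t\|$ decrease at rate $\kappa\|\nabla\pi_t\|^2$, and two nearby directions can separate at a comparable rate. Exponential estimates therefore call for an exponential moment of $\int\|\nabla\pi_t\|^2\ud t$. The lack of such moments is pointed out in \cite{PSR}. We take from \cite{HR,HPRY} the underlying mechanism, namely that noise moves energy to low frequencies where it survives dissipation, and the idea of exploiting it along a sequence of stopping times. The new ingredient is an estimate on this transfer which is polynomial both in the loss of norm and in the probability of failure. When $\|\nabla\pi\|=R$ is large, we exhibit one deterministic Cameron--Martin direction along which a low Fourier coefficient of the solution is strictly monotone. Except with probability $1/R$, this coefficient is then at least $R^{-C}$, which forces $\|\nabla\pi\|$ below $R^{0.96}$.

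The second obstacle is that the direction $\pi_t$ is not forced directly. The gap in \cite{HR} comes from a strong Feller property, which is not expected here. We show instead that the top exponent is simple, so that two directions driven by the same velocity approach each other exponentially fast. This part adapts the martingale argument of Furstenberg \cite{Fu} and Guivarc'h--Raugi \cite{GR} and the contraction argument of Le Page \cite{LP}, with recurrence to compact sets in place of compactness. Our use of analyticity in the control has a precedent in \cite{PSR}. The limit theorems then follow by the Nagaev--Guivarc'h method \cite{HH}, and the analyticity of $\lambda$ in the force is an analogue of a theorem of Peres \cite{Pe}.

We close with the limits of the result. The noise acts on every Fourier mode, as it does in \cite{HPRY,LLL,PSR}. The constants depend on $\nu$ and $\kappa$ in a way that we do not quantify, so nothing is claimed about the bounds uniform in $\kappa$ that are known for some white-in-time flows \cite{St}. We also do not determine the sign of $\lambda$ for (LNS). Bedrossian and Punshon-Smith \cite{BPS} prove that Galerkin exponents are positive at small viscosity, but their threshold depends on $N$.

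\subsection*{Notations}

We write $H^s$ for the Sobolev space of real mean-zero functions or of real mean-zero divergence-free fields, as the context requires. Its norm is $\|\xi\|_s=\|(-\Delta)^{s/2}\xi\|_{L^2}$ and its inner product is $\langle\cdot,\cdot\rangle_s$. The index $s=0$ is omitted, and operator norms refer to $H^0$. The projection on wave numbers $|k|\le N$ is $\Pi_N$. We write $S_{s,t}$ for the solution operator of \eqref{e:lin} from time $s$ to time $t$. Constants $c,C$ may change from line to line and may depend on $\nu,\kappa,f$ and the law of $W$. They never depend on the initial condition or on $N$.

\section{Preliminaries and main results}

The following assumption is in force throughout.

\begin{assumption}\label{a:noise}
We have $W=\sum_{k\in\ZZ^2\setminus\{0\}}b_ke_k\beta^k$, where $(e_k)$ is the real orthonormal Fourier basis of divergence-free fields and the $\beta^k$ are independent Brownian motions. For some $\alpha>5$ we have $c|k|^{-\alpha}\le b_k\le C|k|^{-\alpha}$ and $f\in H^\alpha$.
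\end{assumption}

The forcing path $Y_t=W_t+tf$ is then continuous in $H^4$, and \eqref{e:sns} has a unique stationary measure $\rho$. These and other standard facts are collected in Section~\ref{s:basic}. The Galerkin system of size $N$ is obtained by applying $\Pi_N$ to the data and to the right-hand sides of \eqref{e:sns} and \eqref{e:lin}. Its top exponent is $\lambda^N$.

\subsection{Formula for the top Lyapunov exponent}

Let $\mathbf P$ be the set of lines in $H^1$. We identify a line with a vector $\pi$ such that $\|\pi\|=1$, up to sign, and we use the distance $d(\pi,\pi')=\|\pi\wedge\pi'\|$, the sine of the angle in $L^2$. The projective process $z_t=(u_t,\pi_t)$ is Markov on $\mX=H^1\times\mathbf P$, with semigroup $\mP_t$. Unless stated otherwise, $\mX$ carries the $L^2$ topology in both variables. We set
\[
R_t=\|\pi_t\|_1\ge1,\qquad M_t=\|u_t\|_2,\qquad I_t=\int_0^t(R_s^2+M_s^2)\ud s\ge t .
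\]
The norm of the solution is an additive functional of $z$, because
\begin{equation}\label{e:radial}
\log\|S_t\pi_0\|=-\int_0^t\big(\kappa R_s^2+\langle L_{u_s}\pi_s,\pi_s\rangle\big)\ud s .
\end{equation}
With $\ell(z)=\EE_z\log\|S_1\pi\|$, the Furstenberg--Khasminskii formula reads $\lambda=\mu(\ell)$, where $\mu$ is the stationary law of $z$.

\subsection{The Lyapunov functional}

For $z=(u,\pi)$ and $\eta>0$ define
\[
\fh(z)=1+\|u\|_1^2+\log\|\pi\|_1,\qquad \fG(z)=e^{\eta\fh(z)} .
\]
The sublevel sets of $\fh$ are compact in $\mX$. For $\beta\in(0,1)$, let $\mB$ be the Banach space of measurable $\varphi\colon\mX\to\mathbb C$ for which
\[
\|\varphi\|_{\mB}=\sup_z\frac{|\varphi(z)|}{\fG(z)}+\sup_{u,\ \pi\ne\pi'}\frac{|\varphi(u,\pi)-\varphi(u,\pi')|}{d(\pi,\pi')^\beta\,(\fG(u,\pi)+\fG(u,\pi'))}<\infty .
\]
No continuity in $u$ is required. Convergence in the dual of $\mB$ is thus of total variation type in the velocity and of Wasserstein type in the direction.

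\subsection{Main results}

All statements apply to both (PSA) and (LNS). The first provides the exponential moments.

\begin{theorem}\label{t:lyap}
There exist $\eta_0,\ve_0,C>0$ and $q\in(0,1)$ such that for all $z\in\mX$, $\eta\in(0,\eta_0]$ and $t\in[1,2]$,
\[
\EE_z\exp\big(\eta(\fh(z_t)+\ve_0I_t)\big)\le\exp\big(\eta(q\fh(z)+C)\big).
\]
The same bound holds for every Galerkin system with $N\ge5$.
\end{theorem}

By iteration, for all $t\ge1$ and $\eta\le\eta_0$,
\begin{equation}\label{e:iter}
\EE_ze^{\eta\fh(z_t)}\le e^{\eta(q\fh(z)+C)},\qquad
\EE_ze^{\eta(\fh(z_t)+\ve_0I_t)}\le e^{\eta(q\fh(z)+Ct)} .
\end{equation}
In particular, some fixed sublevel set of $\fh$ is visited at infinitely many integer times, almost surely and from every starting point. Stationary measures exist by the Krylov--Bogolyubov argument, and each of them integrates $e^{\eta_0\fh}$. We now come to the main theorem.

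\begin{theorem}\label{t:gap}
There exists $c_0>0$ such that the following holds for all $0<\eta\le\eta_0/4$ and $0<\beta\le c_0\eta$. The projective process has a unique stationary measure $\mu$, and there are $C,\gamma>0$ such that
\[
\|\mP_t\varphi-\mu(\varphi)\|_{\mB}\le Ce^{-\gamma t}\|\varphi\|_{\mB},\qquad t\ge1,\quad\varphi\in\mB .
\]
Moreover, the top exponent is finite and simple, and $\lambda=\mu(\ell)$.
\end{theorem}

The gap determines the fluctuations of $\lambda_t=t^{-1}\log\|S_t\pi_0\|$.

\begin{corollary}\label{c:limit}
There exist $s_0>0$ and a function $\Lambda$, holomorphic near $\{|s|\le s_0\}$, with $\Lambda(0)=0$, $\Lambda'(0)=\lambda$ and $\sigma^2:=\Lambda''(0)>0$, such that for every $z\in\mX$:
\begin{enumerate}
\item For real $|s|\le s_0$, we have $t^{-1}\log\EE_z\|S_t\pi\|^s\to\Lambda(s)$ as $t\to\infty$.
\item For $t\ge1$, we have $|\EE_z\lambda_t-\lambda|\le C\fG(z)/t$ and
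\[
\sup_{x\in\RR}\Big|\PP_z\big(\sqrt t\,(\lambda_t-\lambda)\le\sigma x\big)-\int_{-\infty}^x\frac{e^{-y^2/2}}{\sqrt{2\pi}}\ud y\Big|\le\frac{C\fG(z)}{\sqrt t}.
\]
\item Let $\Lambda^*$ be the Legendre transform of $\Lambda|_{[-s_0,s_0]}$. For all sufficiently small $\ve>0$,
\[
\lim_{t\to\infty}\frac1t\log\PP_z\big(\pm(\lambda_t-\lambda)>\ve\big)=-\Lambda^*(\lambda\pm\ve)<0 .
\]
\end{enumerate}
\end{corollary}

It also controls the dependence of the exponent on the equation.

\begin{corollary}\label{c:galerkin}
There exist $c,C>0$ such that $|\lambda^N-\lambda|\le CN^{-c}$ for all $N\ge5$.
\end{corollary}

\begin{corollary}\label{c:analytic}
The map $f\mapsto\lambda$ is real analytic on $H^\alpha$.
\end{corollary}

\begin{remark}
Consider a family of forces $af$ with $a\in\RR$. By Corollary~\ref{c:analytic}, the exponent of (LNS) either vanishes for all $a$ or vanishes only at isolated values of $a$. By Corollary~\ref{c:galerkin}, it is positive if and only if $\liminf_N\lambda^N>0$.
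\end{remark}

\section{The Lyapunov functional and dissipation estimates}\label{s:lyap}

Everything in this section and in Section~\ref{s:inst} holds for the Galerkin systems with the same proofs. Integration by parts gives
\begin{equation}\label{e:weak}
\langle L_v\xi,g\rangle=-\int\xi\,v\cdot\nabla g\quad\text{(PSA)},\qquad
\langle L_v\xi,g\rangle=-\int v\cdot(\nabla g+\nabla g^{T})\xi\quad\text{(LNS)}.
\end{equation}

\subsection{Dissipation estimates}

\begin{lemma}\label{l:diss}
We have
\begin{equation}\label{e:form}
|\langle A\xi,\xi\rangle_k|\le C\|u\|_2\|\xi\|_k^{3/2}\|\xi\|_{k+1}^{1/2}
\end{equation}
if $A=L_u$ and $k\in\{0,1\}$, or if $A\in\{L_u^*,B(u,\cdot)\}$ and $k=2$. Along solutions,
\begin{align}
-2\kappa R_t^2-CM_t^{4/3}&\le\ddt\log\|\zeta_t\|\le-\tfrac\kappa2R_t^2+CM_t^{4/3},\label{e:norm}\\
\ddt\log R_t&\le C\big(M_tR_t^{1/2}+M_t^{4/3}\big).\label{e:freq}
\end{align}
\end{lemma}

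\begin{proof}
In \eqref{e:form}, the terms containing $\nabla^{k+1}\xi$ either vanish or lose a derivative after an integration by parts, because the fields are divergence-free. For $L_u^*$ we use the form \eqref{e:weak}. What remains is bounded by $\int|\nabla u||\nabla^k\xi|^2$ and, if $k\ge1$, by $\int|\nabla^2u||\nabla^{k-1}\xi||\nabla^k\xi|$. We conclude with $\|g\|_{L^{8/3}}\le C\|g\|^{3/4}\|g\|_1^{1/4}$ and $\|g\|_{L^4}\le C\|g\|^{1/2}\|g\|_1^{1/2}$.

The bound \eqref{e:norm} follows from \eqref{e:radial}, the case $k=0$ and Young's inequality. Next set $D=\|(\Delta+R^2)\pi\|$, so that $\|\pi\|_2\le R^2+D$. The usual identity for the Dirichlet quotient \cite{BT} and \eqref{e:form} give
\begin{equation}\label{e:dirichlet}
\tfrac12\ddt R^2=-\kappa D^2+\langle L_u\pi,(\Delta+R^2)\pi\rangle\le-\kappa D^2+CMR^{5/2}+CMR^{3/2}D^{1/2}.
\end{equation}
Maximising over $D$ yields \eqref{e:freq}.
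\end{proof}

We will often use the consequences
\begin{equation}\label{e:crude}
\big|\log\|S_t\pi_0\|\big|\le CI_t,\qquad \log\|S_t\|\le C\int_0^tM_s^{4/3}\ud s\le CI_t .
\end{equation}

\subsection{Construction of the stopping times}

The noise enters through the following statement, which is proved in Section~\ref{s:inst}.

\begin{proposition}\label{p:inst}
There exist $R_\star,C_0$ with the following property. Suppose that $R:=R_0\ge R_\star$ and $M_0\le R^{5/4}$, and let $\tau=R^{-19/10}$. Then with probability at least $1-1/R$,
\[
\sup_{t\le\tau}M_t\le2R^{5/4}\qquad\text{and}\qquad\|S_\tau\pi_0\|\ge R^{-C_0}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t:lyap}]
\emph{Step 1: One attempt.} Start from a state as in Proposition~\ref{p:inst}. For a constant $C_1$ to be chosen, let
\[
\varsigma=\tau\wedge\inf\Big\{t: M_t\ge3R^{5/4}\ \text{ or }\ \int_0^tR_s^2\ud s\ge C_1\log R\Big\}.
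\]
Since $\tau R^{7/4}\to0$ as $R\to\infty$, \eqref{e:freq} and a continuity argument give $R_t\le2R_s$ for $s\le t\le\varsigma$, after increasing $R_\star$ if necessary. On the event of Proposition~\ref{p:inst}, the upper bound in \eqref{e:norm} shows that $\int_0^\tau R_s^2\ud s<C_1\log R$ for a suitable $C_1$. On that event we therefore have $\varsigma=\tau$ and
\[
R_\tau\le2\min_{s\le\tau}R_s\le2(C_1\tau^{-1}\log R)^{1/2}\le R^{0.96}.
\]
With $p=1/(50C_1)$ we obtain
\begin{equation}\label{e:attempt}
\EE\Big[R_\varsigma\exp\Big(p\int_0^\varsigma R_s^2\ud s\Big)\Big]\le R^{0.02}\big(R^{0.96}+2\big)\le R .
\end{equation}

\emph{Step 2: Iteration.} For general initial data, wait until the first time at which $R_t\ge R_\star$ and $M_t\le R_t^{5/4}$. Run one attempt from there, and repeat. The waiting times are attained, because $R$ is continuous and $M$ is lower semicontinuous. From the first attempt onwards $M$ is continuous, and $R$ is locally bounded, so the attempts do not accumulate in finite time. Put
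\[
Z_t=R_t\exp\Big(p\int_0^tR_s^2\ud s-\Gamma\int_0^t(1+M_s^2)\ud s\Big).
\]
Between attempts we have $R_t\le R_\star+M_t^{4/5}$. By \eqref{e:freq}, $Z$ is non-increasing there if $\Gamma$ is large. Across an attempt, the conditional expectation of $Z$ does not increase, by \eqref{e:attempt} and the strong Markov property. Let $T\in[2,3]$ be the first time from $2$ on that is not interior to an attempt. Induction and Fatou's lemma give $\EE Z_T\le R_0$, and hence
\[
\EE\exp\Big(p\int_0^2R_s^2\ud s-\Gamma\int_0^3(1+M_s^2)\ud s\Big)\le R_0 .
\]
We raise the integrand to a small power and use the Cauchy--Schwarz inequality with \eqref{e:moments}. This yields $p_1>0$ such that
\begin{equation}\label{e:expI}
\EE_ze^{aI_2}\le e^{Ca\fh(z)},\qquad0\le a\le p_1 .
\end{equation}

\emph{Step 3: Conclusion.} Let $t\in[1,2]$ and $\ve>0$. There is $s\le1$ with $R_s^2\le I_1$. Integrating \eqref{e:freq} from $s$ to $t$ and using Young's inequality gives $\log R_t\le\ve I_2+C_\ve$. Thus $\fh(z_t)+\ve I_t\le\|u_t\|_1^2+2\ve I_2+C_\ve$. By Cauchy--Schwarz, \eqref{e:moments} and \eqref{e:expI}, for small $\eta$,
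\[
\EE_ze^{\eta(\fh(z_t)+\ve I_t)}\le\exp\big(\eta\,[(e^{-\nu}+C\ve)\fh(z)+C_\ve]\big).
\]
It remains to choose $\ve=\ve_0$ such that $q=e^{-\nu}+C\ve_0<1$.
\end{proof}

By \eqref{e:crude} and \eqref{e:iter} we have $\EE_z\log\|S_n\pi\|\ge-C(n+\fh(z))$. In particular $\lambda>-\infty$.

\section{Proof of the main result}\label{s:main}

The second input is proved in Section~\ref{s:simple}.

\begin{proposition}\label{p:simple}
The following hold.
\begin{enumerate}
\item For $\rho$-almost every $u$ and every $\xi\ne0$, we have $n^{-1}\log\|S_n\xi\|\to\lambda$, $\PP_u$-almost surely.
\item The top exponent is simple, that is, $\lim_nn^{-1}\EE_\rho\log\|\wedge^2S_n\|<2\lambda$.
\end{enumerate}
\end{proposition}

\subsection{Contraction of directions}

\begin{lemma}\label{l:uniform}
Every stationary measure $\mu$ of $\mP_1$ satisfies $\mu(\ell)=\lambda$. Moreover $n^{-1}\EE_z\log\|S_n\pi\|\to\lambda$, uniformly on sublevel sets of $\fh$.
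\end{lemma}

\begin{proof}
The first marginal of $\mu$ is $\rho$, so the first claim follows from Birkhoff's theorem and Proposition~\ref{p:simple}. For the second, let $\fh(z^j)$ be bounded and $n_j\to\infty$. The quantity in question is the integral of $\ell$ against $n_j^{-1}\sum_{i<n_j}\mP_i(z^j,\cdot)$. By \eqref{e:iter} these measures have bounded integrals of $\fG$. They are therefore tight, and their limit points are stationary. By \eqref{e:crude}, \eqref{e:iter} and Lemma~\ref{l:path}, we have $|\ell|\le C\fh$ and $\ell$ is continuous on sublevel sets. Hence we may pass to the limit.
\end{proof}

In the rest of this subsection, $z=(u,\pi)$ and $z'=(u,\pi')$ have the same velocity and are driven by the same noise. Primes refer to the second trajectory, and $\fH_t=\fh(z_t)+\fh(z_t')$.

\begin{proposition}\label{p:contract}
There exist $\beta_0,\gamma_0,A_0>0$ such that for all $\beta\le\beta_0$ and all integers $n\ge0$,
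\[
\EE\,d(\pi_n,\pi_n')^\beta\le d(\pi,\pi')^\beta e^{\beta(A_0\fH_0-\gamma_0n)} .
\]
\end{proposition}

\begin{proof}
By Proposition~\ref{p:simple}, there is $\delta>0$ such that the exponent of $\wedge^2S_n$ is less than $2\lambda-3\delta$. Define
\[
K_n=\max\big(\|\wedge^2S_n\|,e^{(2\lambda-3\delta)n}\big),\qquad G_n=\frac{K_n}{\|S_n\pi\|\,\|S_n\pi'\|}.
\]
Then $d(\pi_n,\pi_n')\le G_nd(\pi,\pi')$, and $|\log G_n|\le C(I_n+I_n')$ by \eqref{e:crude}.

The sequence $\log K_n$ is subadditive, and $k^{-1}\EE_\rho\log K_k\to2\lambda-3\delta$ by Kingman's theorem. Split $[0,n]$ into blocks of a large fixed length $k$, and apply \eqref{e:harris} to $u\mapsto\EE_u\log K_k$. This gives $\limsup_nn^{-1}\EE_u\log K_n\le2\lambda-3\delta$, uniformly on bounded subsets of $H^1$. Together with Lemma~\ref{l:uniform}, it follows that for every $L$ and all large $n\ge L$,
\[
\EE\log G_n\le-2\delta n\qquad\text{if }\fH_0\le L .
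\]
In general $\EE\log G_n\le C(n+\fH_0)$ by \eqref{e:iter}. So for all initial data,
\[
\EE\log G_n\le-2\delta n+C_2n\fH_0/L,
\]
where $C_2$ is independent of $L$ and $n$.

Set $A=C_2n/((1-q)L)$ and $X=\log G_n+A(\fH_n-\fH_0)$. Since $\EE\fH_n\le q\fH_0+C$, we get $\EE X\le-2\delta n+CA$. We first fix $L$ so large that $CA\le\delta n$. We then fix $n$ so large that $\delta n\ge2$, and that $A$ is large enough to ensure $|\log G_j|\le A\ve_0(I_j+I_j')$ for all $j$. By \eqref{e:iter} and Cauchy--Schwarz, if $\beta A\le\eta_0/2$ then
\[
\EE e^{\beta X}\le\exp\big(\beta A(Cn-(1-q)\fH_0)\big).
\]
This is at most $e^{-\beta}$ when $\fH_0$ exceeds some level $L_1$. When $\fH_0\le L_1$, the variable $|X|$ has a uniformly bounded exponential moment and $\EE X\le-2$. In that case $\EE e^{\beta X}\le1-2\beta+C\beta^2\le e^{-\beta}$ for small $\beta$.

By the Markov property, $\EE[d(\pi_{jn},\pi_{jn}')^\beta e^{\beta A\fH_{jn}}]\le e^{-\beta j}d(\pi,\pi')^\beta e^{\beta A\fH_0}$ for all $j$. The times between multiples of $n$ are covered by one more application of \eqref{e:iter}.
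\end{proof}

\begin{lemma}\label{l:twist}
Let $\eta\le\eta_0/4$ and $\beta,|s|\le c_0\eta$, where $s\in\mathbb C$ and $c_0$ is small. Let $t\in[1,2]$, and let $\mathcal E$ be a function of the noise with $\EE|\mathcal E|^4\le2$. Then the operators
\[
\varphi\mapsto\big(z\mapsto\EE_z[\mathcal E\,\|S_t\pi\|^s\varphi(z_t)]\big)
\]
are bounded on $\mB$, uniformly in $s$, $t$ and $\mathcal E$.
\end{lemma}

\begin{proof}
Write $J=I_t+I_t'$ and $d=d(\pi,\pi')$. By \eqref{e:crude},
\[
d(\pi_t,\pi_t')\le e^{CJ}d,\qquad\big|\log\|S_t\pi\|-\log\|S_t\pi'\|\big|\le\min(CJ,e^{CJ}d)\le C_\beta e^{C\beta J}d^\beta .
\]
The difference of the integrands at $z$ and $z'$ is therefore at most
\[
C_\beta\|\varphi\|_{\mB}\,d^\beta\,|\mathcal E|\,e^{C(\beta+|s|)J}\,(\fG(z_t)+\fG(z_t')).
\]
By H\"older's inequality and Theorem~\ref{t:lyap}, the product of the last three factors has expectation at most $Ce^{C(\beta+|s|)\fH_0}(\fG(z)+\fG(z'))^q$. For small $c_0$ this is bounded by $C(\fG(z)+\fG(z'))$. The first term of the norm is treated in the same way.
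\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:gap}]
Let $\|\varphi\|_{\mB}\le1$. By Cauchy--Schwarz, Proposition~\ref{p:contract} and \eqref{e:iter}, for $n\ge1$ and small $c_0$,
\begin{equation}\label{e:holder}
|\mP_n\varphi(z)-\mP_n\varphi(z')|\le Ce^{-\beta\gamma_0n}d(\pi,\pi')^\beta(\fG(z)+\fG(z')).
\end{equation}
This controls the second term of the norm.

For the first term, fix $\pi_\circ$ with $\|\pi_\circ\|_1=1$ and put $\psi(u)=\mP_n\varphi(u,\pi_\circ)$. By \eqref{e:holder} we have $|\mP_n\varphi-\psi|\le Ce^{-\beta\gamma_0n}\fG$. The function $\psi$ depends only on the velocity and satisfies $|\psi(u)|\le Ce^{\eta\|u\|_1^2}$. Hence \eqref{e:harris} gives $|\mP_n\psi-\rho(\psi)|\le Ce^{-\gamma n}\fG$. Combining the two bounds, and decreasing $\gamma$,
\[
|\mP_{2n}\varphi-\rho(\psi)|\le Ce^{-\gamma n}\fG .
\]
Integrating against any stationary measure $\mu$ of $\mP_1$ shows that $|\rho(\psi)-\mu(\varphi)|\le Ce^{-\gamma n}$. This proves the gap at even times, and also that $\mu$ is unique. By uniqueness, $\mu$ is stationary for every $\mP_t$. Lemma~\ref{l:twist} with $s=0$ extends the estimate to all $t\ge1$. The remaining claims are contained in Proposition~\ref{p:simple} and Lemma~\ref{l:uniform}.
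\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{c:limit}]
Let $\mP_t^s$ be the operator of Lemma~\ref{l:twist} with $\mathcal E=1$. It is bounded uniformly in $s$, and it is holomorphic in $s$ when applied to a function and evaluated at a point. It is therefore holomorphic in operator norm. In particular $\ell=\partial_s\mP_1^s1|_{s=0}$ belongs to $\mB$.

By Theorem~\ref{t:gap} and analytic perturbation theory \cite{HH}, for small $|s|$ the operator $\mP_1^s$ has a simple dominant eigenvalue $e^{\Lambda(s)}$, and the powers of $e^{-\Lambda(s)}\mP_1^s$ are uniformly bounded. Write $t=n+r$ with $r\in[1,2)$. Then $e^{-t\Lambda(s)}(\mP_1^s)^n\mP_r^s1$ is holomorphic in $s$, bounded in $\mB$, and equal to $1$ at $s=0$. By the Schwarz lemma,
\begin{equation}\label{e:quasi}
\EE_z\|S_t\pi\|^s=e^{t\Lambda(s)}\big(1+O(|s|\fG(z))\big),\qquad|s|\le s_0,\quad t\ge1 .
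\end{equation}
Differentiating at $s=0$ gives $\Lambda'(0)=\lambda$ and the bound on $\EE_z\lambda_t$.

Decrease $s_0$ so that the bracket in \eqref{e:quasi} is at least $1/2$ for real $s$ on a recurrent sublevel set. Every $z$ reaches that set with positive probability, and the first claim follows. Assume for the moment that $\sigma^2>0$. The third claim then follows from the first by the G\"artner--Ellis theorem \cite{DZ}. For $|y|\le c\sqrt t$, \eqref{e:quasi} shows that the characteristic function of $\sqrt t(\lambda_t-\lambda)/\sigma$ differs from $e^{-y^2/2}$ by at most $C\fG(z)t^{-1/2}(|y|+|y|^3)e^{-y^2/4}$. Esseen's smoothing inequality gives the second claim.

It remains to show that $\sigma^2>0$. Let $\psi=\sum_{n\ge0}(\mP_n\ell-\lambda)\in\mB$. In this paragraph we give $\mX$ the $H^1$ topology. The series converges locally uniformly, so $\psi$ is continuous. The variable
\[
D=\log\|S_1\pi_0\|-\lambda+\psi(z_1)-\psi(z_0)
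\]
is a martingale increment. Comparing variances with \eqref{e:quasi} gives $\sigma^2=\EE_\mu D^2$.

Suppose that $\sigma=0$. By Lemma~\ref{l:path}, $D$ then vanishes for every $z_0\in\operatorname{supp}\mu$ and every forcing path, and $\operatorname{supp}\mu$ is invariant under all forcing paths. By Lemma~\ref{l:prox} and the remark following it, $(0,\pi_\star)\in\operatorname{supp}\mu$. The path $Y=0$ fixes this point, so $\lambda=-\kappa$. Now apply the shear loop of Lemma~\ref{l:prox}, followed by $n$ time units with $Y=0$. As $n\to\infty$ the direction returns to $\pi_\star$, while the norm is $e^{-\kappa(n+1)}(\varkappa+o(1))$. Summing the identities $D=0$ along this path gives $\varkappa=1$, which contradicts that lemma.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:analytic}]
By Girsanov's theorem, replacing $f$ by $f+g$ amounts to inserting in $\mP_1^s$ the factor
\[
\mathcal E=\exp\sum_k\big(g_k\beta_1^k/b_k-g_k^2/(2b_k^2)\big),\qquad g_k=\langle g,e_k\rangle .
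\]
This factor is holomorphic in $g$ on the complexification of $H^\alpha$, and $\EE|\mathcal E|^4\le2$ near $g=0$. By Lemma~\ref{l:twist}, the dominant eigenvalue $e^{\Lambda(s,g)}$ is jointly holomorphic near $(0,0)$. For real $g$, $\partial_s\Lambda(0,g)$ is the top exponent for the force $f+g$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:galerkin}]
Start the truncated projective process from a stationary velocity and an independent, uniformly distributed direction. Such a direction almost surely grows at rate $\lambda^N$. A limit point $\mu^N$ of the Ces\`aro averages is therefore stationary and satisfies $\EE_{\mu^N}\log\|S_1^N\pi\|=\lambda^N$. By Theorem~\ref{t:lyap}, $\mu^N(e^{\eta_0\fh})\le C$.

Run the full and the truncated systems with the same noise, from the same point of law $\mu^N$. Put $w=u-u^N$ and $\xi=\zeta-\zeta^N$. Since $H^2\subset L^\infty$, testing the equations against $\Pi_Nw$ and $\Pi_N\xi$ gives
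\[
\ddt\|\Pi_Nw\|^2\le C(M+M^N)^2\|w\|^2,\qquad
\ddt\|\Pi_N\xi\|^2\le C(M^N)^2\|\xi\|^2+C\|w\|^2\|\zeta\|_2^2 .
\]
The high modes of $w$ and $\xi$ have norms at most $N^{-1}\|u\|_1$ and $N^{-1}\|\zeta\|_1$. Let $J=I_n+I_n^N$. By \eqref{e:form}, $\sup_{t\le n}\|\zeta_t\|_1^2+\int_0^n\|\zeta_t\|_2^2\ud t\le R_0^2e^{CJ}$. Gronwall's lemma now yields
\[
\sup_{t\le n}\|\xi_t\|\le N^{-1}Ke^{CJ},\qquad K=R_0\big(1+\sup_{t\le n}\|u_t\|_1\big).
\]
With \eqref{e:crude} we get, for $t\le n$ and any $a\in(0,1)$,
\[
\big|\log\|\zeta_t\|-\log\|\zeta_t^N\|\big|\le\min\big(CJ,N^{-1}Ke^{CJ}\big)\le CJ\,(N^{-1}Ke^{CJ})^a .
\]
For a small fixed $a$, the expectation of the right-hand side is at most $N^{-a}e^{Cn}$, by \eqref{e:iter} and Lemma~\ref{l:base}. Taking the difference between the times $n$ and $n-1$,
\[
|\lambda^N-\mu^N(\mP_{n-1}\ell)|\le2N^{-a}e^{Cn}.
\]
By Theorem~\ref{t:gap}, $|\mu^N(\mP_{n-1}\ell)-\lambda|\le Ce^{-\gamma n}$. We conclude by taking $n$ to be a small multiple of $\log N$.
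\end{proof}

\section{High-frequency stochastic instability}\label{s:inst}

We first record how velocity modes act. For $k\in\ZZ^2\setminus\{0\}$, let $\mathsf u_k$ be the complex divergence-free field with curl $e^{ik\cdot x}$. Let $\phi_j=e^{ij\cdot x}$ and $\iota=0$ for (PSA), and let $\phi_j=\mathsf u_j$ and $\iota=1$ for (LNS). With $k\times j=k_1j_2-k_2j_1$, a direct computation gives
\begin{equation}\label{e:coef}
L_{\mathsf u_k}\phi_j=c(k,j)\,\phi_{j+k},\qquad c(k,j)=(k\times j)\big(|k|^{-2}-\iota|j|^{-2}\big).
\end{equation}
The next lemma says that any direction can be coupled to one of the lowest modes, with a coefficient of order one.

\begin{lemma}\label{l:couple}
Let $5\le N\le\infty$, and let $\pi=\Pi_N\pi$ satisfy $\|\pi\|=1$ and $\|\pi\|_1=R$. There exist a real unit Fourier mode $e$ of wave number at most $\sqrt2$, and a real divergence-free field $v$ with $\|v\|=1$ and wave numbers at most $\min(N,CR)$, such that $\langle L_v\pi,e\rangle\ge c$.
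\end{lemma}

\begin{proof}
Let $v_e\in H^0$ represent the functional $v\mapsto\langle L_v\pi,e\rangle$. By \eqref{e:weak}, $\|v_e\|_1\le CR$. It thus suffices to show that $\sum_e\|\Pi_Nv_e\|^2\ge c$, since we can then discard the wave numbers above $CR$ and normalise.

For normalised modes, \eqref{e:coef} shows that mode $j$ is sent to mode $n$ by the velocity mode $k=n-j$, with a coefficient whose modulus is a fixed multiple of
\[
\frac{|n\times j|}{|n-j|}\quad\text{(PSA)},\qquad\frac{|n\times j|\,\big|2j\cdot n-|n|^2\big|}{|n|\,|j|\,|n-j|}\quad\text{(LNS)}.
\]
For fixed $n$, distinct $j$ correspond to distinct $k$. So we only need to find, for each $0<|j|\le N$, some $n$ with $0<|n|\le\sqrt2$ and $|n-j|\le N$ for which the coefficient is bounded below.

If $|j|\ge3$, one of the eight possible $n$ makes an angle between $20^\circ$ and $65^\circ$ with $j$. For this $n$ we have $|n\times j|\ge|j|/3$ and $2j\cdot n-|n|^2\ge|j|/3$, and in particular $|n-j|<|j|$. If $|j|<3$, take any $n$ that makes an obtuse angle with $j$ and is not parallel to it.
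\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:inst}]
Throughout the proof $R$ is large. Consider the convex set of forcing paths
\[
\mathcal Y=\{Y:\|Y_t\|_4\le t^{1/4}\text{ for all }t\le\tau\}.
\]
By Brownian scaling, $\PP(Y\notin\mathcal Y)\le R^{-2}$. Let $e$ and $v$ be given by Lemma~\ref{l:couple} for $\pi_0$, and define
\[
\Phi(Y)=\langle S_\tau\pi_0,e\rangle,\qquad g_t=S_{t,\tau}^*e .
\]
We will show that $\Phi$ is strictly monotone on $\mathcal Y$ along one fixed direction.

\emph{Step 1: Bounds on $\mathcal Y$.} The function $y=u-Y$ solves $\partial_ty=\nu\Delta u-B(u,y)-B(u,Y)$. By \eqref{e:form} and Young's inequality,
\[
\ddt(1+\|y\|_2)\le C(1+\|y\|_2)^{7/3}.
\]
Since $\tau R^{5/3}\to0$, this gives $M_t\le2R^{5/4}$ on $[0,\tau]$, and then $\int_0^\tau M_t^{4/3}\ud t\to0$. By \eqref{e:form}, the solution operators of (PSA) and (LNS) have norm at most $2$ on $H^0$ and $H^1$ over this interval. The same holds for their adjoints on $H^2$. Now $g-e$ solves the adjoint equation with source $\kappa\Delta e-L_u^*e$, whose $H^2$ norm is at most $CR^{5/4}$ by \eqref{e:weak}. Hence
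\begin{equation}\label{e:g}
\|g_t-e\|_2\le C\tau R^{5/4}=CR^{-0.65}.
\end{equation}
By \eqref{e:weak} we also have, for any fields $w$ and $g$,
\begin{equation}\label{e:tri}
|\langle L_w\zeta_t,g\rangle|\le C\|w\|\,\|\zeta_t\|_{L^4}\|\nabla g\|_{L^4}\le CR^{1/2}\|w\|\,\|g\|_2 .
\end{equation}
Let $t_\star=R^{-48}$. For $t\le t_\star$, the equations give $\|u_t-u_0\|\le2R^{-12}$ and $\|\zeta_t-\pi_0\|_{-1}\le CR^{-46}$. By interpolation,
\begin{equation}\label{e:short}
\|u_t-u_0\|_1+\|\zeta_t-\pi_0\|\le CR^{-5},\qquad t\le t_\star .
\end{equation}

\emph{Step 2: The direction.} Write $\mathsf L_u$ for the operator of (LNS), composed with $\Pi_N$ in the Galerkin case. Choose a smooth $\chi\colon[0,\tau]\to[0,1]$ supported in $(0,t_\star)$, with $\int\chi=t_\star/2$ and $|\dot\chi|\le C/t_\star$. Define $h$ by $h_0=0$ and
\[
\dot h=\dot\chi\,v+\chi\,\big(-\nu\Delta v+\Pi_{R^5}\mathsf L_{u_0}v\big).
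\]
The path $h$ is deterministic, and its Cameron--Martin norm $|h|$ is at most $R^C$ by Assumption~\ref{a:noise}.

The derivative of $u$ in the direction $h$ equals $\chi v+r$, where $r_0=0$ and
\[
\partial_tr=\nu\Delta r-\mathsf L_ur+\chi\,\big(\Pi_{R^5}\mathsf L_{u_0}v-\mathsf L_{u_t}v\big).
\]
Since $\|v\|_2\le CR^2$, the last bracket has norm at most
\[
C\big(R^{-5}\|u_0\|_2+\|u_t-u_0\|_1\big)\|v\|_2\le CR^{-1}
\]
on the support of $\chi$. Thus $\sup_{t\le\tau}\|r_t\|\le Ct_\star/R$. By Duhamel's formula and \eqref{e:g}--\eqref{e:short},
\[
D_h\Phi=-\int_0^\tau\langle L_{\chi v+r}\zeta_t,g_t\rangle\ud t=-\frac{t_\star}2\big(\langle L_v\pi_0,e\rangle+O(R^{-0.15})\big)\le-ct_\star
\]
at every point of $\mathcal Y$.

\emph{Step 3: Conclusion.} Write $Y=Y^\perp+Xh/|h|$, where $X$ is Gaussian with variance one and independent of $Y^\perp$. Given $Y^\perp$, the values of $X$ for which $Y\in\mathcal Y$ form an interval. On this interval $\partial_X\Phi\le-R^{-C_3}$ for some constant $C_3$. Therefore
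\[
\PP\big(Y\in\mathcal Y,\ |\Phi|\le R^{-C_3-2}\big)\le R^{-2}.
\]
Since $\|S_\tau\pi_0\|\ge|\Phi|$, the proposition holds with $C_0=C_3+2$.
\end{proof}

\section{Simplicity of the top exponent}\label{s:simple}

\subsection{Controllability}

A \emph{loop} is a smooth map $v$ from $[0,1]$ to a finite-dimensional space of real divergence-free trigonometric polynomials with mean zero, vanishing near $0$ and $1$. Let $S[v]$ be the time-one solution operator of \eqref{e:lin} with $u=v$. On any finite-dimensional space of loops, $S[v]$ is an entire function of $v$, given by its Dyson series.

Each loop is the solution of \eqref{e:sns} from $u_0=0$ for some forcing path. Moreover, any $u_0$ can be steered to $0$ in time $2$. Indeed, we can take $Y=0$ on $[0,1]$, which makes $u_1$ smooth, and then prescribe $u_t=(2-t)u_1$.

\begin{lemma}\label{l:irred}
For all non-zero $\xi,g\in H^0$ there is a loop $v$ with $\langle S[v]\xi,g\rangle\ne0$.
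\end{lemma}

\begin{proof}
Suppose not. The second-order term of the Dyson series then vanishes. We complexify it and localise it at two times $0<t_1<t_2<1$. Writing $\xi=\sum\xi_j\phi_j$ and $g_j=\int\phi_j\cdot g$, we find for all non-parallel $k_1,k_2$ that
\[
\sum_j\xi_j\,g_{j+k_1+k_2}\,c(k_1,j)\,c(k_2,j+k_1)\,e^{-\kappa|j+k_1+k_2|^2}\,e^{2\kappa(t_1j\cdot k_1+t_2j\cdot k_2)}=0 ,
\]
where terms involving a zero wave vector are omitted. The sum is entire in $(t_1,t_2)$, and $j\mapsto(j\cdot k_1,j\cdot k_2)$ is injective.-Taking $t_1,t_2$ imaginary, we see that every term vanishes.

Choose $j$ with $\xi_j\ne0$. Since $g$ is real, there is $j'\ne j$ with $g_{j'}\ne0$. Put $k_1=m-j$ and $k_2=j'-m$. For $m$ outside a finite union of lines and circles, $k_1$ and $k_2$ are not parallel and $c(k_1,j)\,c(k_2,m)\ne0$. This is a contradiction.
\end{proof}

Let $\mathcal S$ be the norm closure of the set of real multiples of finite products of the operators $S[v]$. It is a semigroup. For $i=1,2$, let $Q_i$ be the orthogonal projection on the two modes of wave number one that depend only on $x_i$, and let $Q=Q_1+Q_2$.

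\begin{lemma}\label{l:prox}
There is a shear loop $v$ such that $e^\kappa QS[v]Q=Q_1+\varkappa Q_2$, with $\varkappa>0$ and $\varkappa\ne1$. Moreover, $\mathcal S$ contains the orthogonal projection on a line $\pi_\star$ in the range of $Q_2$.
\end{lemma}

\begin{proof}
We have $Q=\lim_ne^{\kappa n}S[0]^n\in\mathcal S$. Fix a non-zero $\chi\ge0$ in $C_c^\infty(0,1)$. For a loop $\ve\chi(t)w$, a transition between modes of wave number one through an intermediate mode $m$ enters the Dyson series at order $\ve^2$. Its weight is
\[
a_{|m|^2}=\iint_{s<t}\chi(s)\chi(t)e^{-\kappa(|m|^2-1)(t-s)}\ud s\ud t>0 .
\]

First take the shear $w=\mathsf u_{(2,0)}+\mathsf u_{(-2,0)}$. By \eqref{e:coef}, $L_w$ annihilates the modes $\pm(1,0)$, preserves $j_2$, and has real coefficients. So $e^\kappa QS[v]Q=Q_1+\varkappa Q_2$ with $\varkappa$ real. The transitions $(0,1)\to(\pm2,1)\to(0,1)$ give
\[
\varkappa=1-8a_5\big(\tfrac14-\iota\big)\big(\tfrac14-\tfrac\iota5\big)\ve^2+O(\ve^3),
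\]
which differs from $1$ for small $\ve\ne0$. Taking powers shows that $Q_1$ or $Q_2$ lies in $\mathcal S$. By the symmetry exchanging the two coordinates, $Q_2\in\mathcal S$.

Next take $w=\sum\mathsf u_{(\pm2,\pm1)}$, summed over the four choices of signs. The coefficients \eqref{e:coef} are real and satisfy $c(-k,-j)=c(k,j)$. In the basis $\phi_{(0,1)},\phi_{(0,-1)}$, the operator $e^\kappa Q_2S[v]Q_2$ is therefore a real matrix $\left(\begin{smallmatrix}a&b\\b&a\end{smallmatrix}\right)$, with $a=1+O(\ve^2)$. The transitions $(0,1)\to(\pm2,0)\to(0,-1)$ give
\[
b=8a_4\big(\tfrac15-\iota\big)\big(\tfrac15-\tfrac\iota4\big)\ve^2+O(\ve^3)\ne0 .
\]
The eigenvalues $a\pm b$ have different moduli, so the normalised powers converge to an orthogonal projection of rank one.
\end{proof}

Together with Lemma~\ref{l:irred}, this shows that every point of $\mX$ can be steered arbitrarily close to $(0,\pi_\star)$. One more unit of time with $Y=0$ makes the approximation hold in $H^1$.

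\subsection{The adjoint direction}

Let $\omega=(u_0,Y)$ have law $\rho\otimes\PP$, and let $\vartheta$ be the unit time shift, which is ergodic. The operator $S_1(\omega)$ is compact, $\log^+\|S_1\|$ is integrable, and $\lambda>-\infty$. We use the following form of the multiplicative ergodic theorem \cite{Ru,LL}.

There are an integer $m\ge1$ and a measurable family of closed subspaces $V(\omega)$ of codimension $m$, such that $\lim_nn^{-1}\log\|S_n\xi\|$ equals $\lambda$ for $\xi\notin V(\omega)$ and is smaller for $\xi\in V(\omega)$. The second claim of Proposition~\ref{p:simple} is equivalent to $m=1$. Over a two-sided extension, $V$ has an equivariant complement $E$. This complement is determined by the past, and $n^{-1}\log\det(S_n|_E)\to m\lambda$.

Since $S_1^*$ is injective, it maps $V(\vartheta\omega)^\perp$ isomorphically onto $V(\omega)^\perp$. The projective spaces of these fibres are compact. Measurable families of probability measures on them form a compact convex set in the narrow topology. By the Markov--Kakutani theorem, there is such a family with
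\[
\bar\fn_\omega=(S_1^*(\omega))_\#\bar\fn_{\vartheta\omega},
\]
where $\#$ denotes the push-forward on lines. Set $\fn_u=\EE\,\bar\fn_{(u,Y)}$. This is a probability measure on the lines of $H^0$, and for $\rho$-almost every $u$,
\begin{equation}\label{e:n}
\fn_u=\EE_u\big[(S_1^*)_\#\fn_{u_1}\big].
\end{equation}
The law of $u_1$ is absolutely continuous with respect to $\rho$ for every $u$. We may therefore redefine $\fn_u$ on a null set so that \eqref{e:n} holds for all $u\in H^1$.

\begin{lemma}\label{l:nondeg}
The map $u\mapsto\fn_u$ is weakly continuous for the $L^2$ topology. For all $u\in H^1$ and all $\xi\ne0$,
\[
p(u,\xi):=\fn_u(\{g:\langle\xi,g\rangle=0\})=0 .
\]
\end{lemma}

\begin{proof}
Let $u^j\to u$ and use the same noise for all $j$. Then $(u_1^j,S_1^j)\to(u_1,S_1)$ almost surely, and the laws of $u_1^j$ converge in total variation. By Lusin's theorem, $\fn$ is continuous on a compact set that contains $u_1$ with probability close to one. For large $j$, this set also contains $u_1^j$ with probability close to one. Hence $\fn_{u_1^j}\to\fn_{u_1}$ in probability, and continuity follows from \eqref{e:n}.

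It follows that $p$ is upper semicontinuous on $\mX$, and $p=\mP_1p$ by \eqref{e:n}. Stop the martingale $p(z_n)$ when it enters the recurrent compact set provided by \eqref{e:iter}. This shows that $p$ attains its supremum $p_\star$ over $\mX$. From a maximiser, we have $p(z_n)=p_\star$ almost surely. By semicontinuity and Lemma~\ref{l:path}, the same holds for every forcing path. Steering the velocity to zero, we find $\xi\ne0$ such that $p(0,S[v]\xi)=p_\star$ for all loops $v$.

Let $v_1,v_2,\dots$ be loops whose span is dense among all loops in $L^4([0,1]\times\TT^2)$. Let $Z_k$ be the set of lines $g$ for which the entire function
\[
a\mapsto\Big\langle S\Big[\sum_{i\le k}a_iv_i\Big]\xi,g\Big\rangle
\]
vanishes identically. For any other $g$, its zero set is Lebesgue null. Integrating over $a\in[0,1]^k$ gives $p_\star=\fn_0(Z_k)$. By Lemma~\ref{l:irred} the sets $Z_k$ decrease to the empty set, so $p_\star=0$. Finally, \eqref{e:n} extends the result from $\xi\in H^1$ to $\xi\in H^0$.
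\end{proof}

The lemma implies the first claim of Proposition~\ref{p:simple}. Indeed, $\xi\in V(\omega)$ forces $\bar\fn_\omega(\xi^\perp)=1$, so that $\PP_u(\xi\in V)\le p(u,\xi)=0$ for $\rho$-almost every $u$.

\subsection{Alignment}

For $(\xi,\xi')\ne(0,0)$, let $\fm(u,\xi,\xi')$ be the law under $\fn_u$ of the ratio $[\langle\xi,g\rangle:\langle\xi',g\rangle]\in\RR\mathrm P^1$. By Lemma~\ref{l:nondeg}, $\fm$ is well defined and weakly continuous. It has no atoms if $\xi$ and $\xi'$ are independent, and it equals $\delta_{[a:b]}$ if $(\xi,\xi')=(a\pi,b\pi)$.

\begin{lemma}\label{l:align}
Let $u\in H^1$ and $\xi,\xi'\in H^1\setminus\{0\}$. Almost surely, the following holds along every sequence $n\to\infty$ on which $\fh(u_n,[S_n\xi])$ and $\fh(u_n,[S_n\xi'])$ stay bounded. The angle between the lines $[S_n\xi]$ and $[S_n\xi']$ tends to zero, and $\|S_n\xi\|/\|S_n\xi'\|$ converges to a limit in $(0,\infty)$.
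\end{lemma}

\begin{proof}
Consider the Markov chain $x_n=(u_n,S_n\xi,S_n\xi')$, with the pair of vectors normalised jointly in $L^2$. By \eqref{e:n}, $\fm(x_n)$ is a measure-valued martingale, so it has an almost sure limit $\fm_\infty$. Since $\EE\fm_\infty=\fm(x_0)$, this limit almost surely gives no mass to $[1:0]$ or $[0:1]$.

Let $U_\ve$ be the open set of states $x$ for which $\fm(x)$ is at distance less than $\ve$ from a Dirac mass, in some metric for weak convergence. Every state can be steered into $U_\ve$. To see this, steer the velocity to zero, and use Lemma~\ref{l:irred} to make one of the two vectors not orthogonal to $\pi_\star$. Then approximate the projection of Lemma~\ref{l:prox}.

By Lemma~\ref{l:path}, the probability of ever entering $U_\ve$ is thus positive and lower semicontinuous in the starting point. It is therefore bounded below on compact sets. By \eqref{e:iter}, applied to the sum of the two Lyapunov functionals, the chain visits a fixed compact set infinitely often. L\'evy's zero--one law shows that it visits $U_\ve$ infinitely often. Hence $\fm_\infty=\delta_{[a:b]}$ for some random $a,b\ne0$.

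Along a sequence as in the statement, $x_n$ is relatively compact. Every limit point $x$ satisfies $\fm(x)=\delta_{[a:b]}$, so its pair of vectors is of the form $(a\pi,b\pi)$ up to normalisation. Both claims follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:simple}]
It remains to exclude $m\ge2$. Take an ergodic stationary measure of $\mP_1$, and consider the corresponding two-sided stationary process together with its noise. The additive cocycle
\[
X_n=m\log\|S_n\pi_0\|-\log\det(S_n|_E)
\]
is integrable. It has mean zero, by the first claim of the proposition. The space $E$ is finite-dimensional and lies in $H^1$, because it is in the range of the cocycle. So for large $L$, the event
\[
\mathcal G=\big\{\fh(z_0)\le L,\ \|\xi\|_1\le L\|\xi\|\text{ for all }\xi\in E\big\}
\]
has positive probability. By Atkinson's recurrence theorem \cite{At}, for almost every point of $\mathcal G$ there are infinitely many $n$ such that the shift by $n$ lies in $\mathcal G$ and $|X_n|\le1$.

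Let $\xi_1,\dots,\xi_m$ be an orthonormal basis of $E$ that is measurable with respect to the past. The future noise is independent of the past, so Lemma~\ref{l:align} applies to each pair $(\pi_0,\xi_i)$. Along the above sequence, the ratios $\|S_n\xi_i\|/\|S_n\pi_0\|$ are therefore bounded, and all the $S_n\xi_i$ become parallel. If $m\ge2$, this gives $\det(S_n|_E)=o(\|S_n\pi_0\|^m)$. Then $X_n\to\infty$ along the sequence, a contradiction.
\end{proof}

\section{Basic properties of the velocity and the cocycle}\label{s:basic}

We collect here the classical facts used above.

\begin{lemma}\label{l:path}
Let $T>0$, and let $\mathcal W$ be the space of continuous paths $Y\colon[0,T]\to H^4$ with $Y_0=0$.
\begin{enumerate}
\item The law of $Y$ has full support in $\mathcal W$.
\item For every $(u_0,Y)\in H^0\times\mathcal W$, the equations \eqref{e:sns} and \eqref{e:lin} have unique solutions, which depend smoothly on $Y$. The map $(u_0,Y)\mapsto(u_T,S_T)\in H^1\times\mathcal L(H^0,H^1)$ is continuous. In particular $S_T$ is compact.
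\item We have $u\in C((0,T];H^2)$. If $u_0\in H^k$ with $k\in\{1,2\}$, then $u\in C_tH^k\cap L^2_tH^{k+1}$.
\item If $u_0\in H^1$, then $S_T$ and $S_T^*$ are injective.
\end{enumerate}
\end{lemma}

\begin{proof}
The first point holds because no $b_k$ vanishes. The next two are the standard pathwise theory for the equation satisfied by $u-Y$; see \cite[Chapter 2]{KS}. For the cocycle, \eqref{e:weak} shows that $S_{0,T/2}\in\mathcal L(H^0)$ depends continuously on $u\in L^4_{t,x}$. Parabolic smoothing on $[T/2,T]$ then gives continuity in $\mathcal L(H^0,H^1)$.

For the last point, note that $\|L_u\xi\|+\|L_u^*\xi\|\le CM\|\xi\|_1$. The identity in \eqref{e:dirichlet} then gives $\ddt R^2\le CM^2R^2$, and likewise for the adjoint equation. Since $M\in L^2_t$, the Dirichlet quotient stays bounded. By \eqref{e:norm}, the norm of the solution cannot reach zero.
\end{proof}

\begin{lemma}\label{l:base}
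For all sufficiently small $\eta>0$, and uniformly over Galerkin truncations,
\begin{equation}\label{e:moments}
\EE_ue^{\eta\|u_t\|_1^2}\le e^{\eta(e^{-\nu t}\|u\|_1^2+C)},\qquad
\EE_u\exp\Big(\eta\int_0^3M_s^2\ud s\Big)\le e^{C\eta(1+\|u\|_1^2)},
\end{equation}
and $\EE_u\sup_{t\le n}\|u_t\|_1^2\le C(n+\|u\|_1^2)$. For the full equation, the law of $u_1$ is continuous in total variation as a function of $u_0\in H^0$. It is absolutely continuous with respect to the unique stationary measure $\rho$. If $|\psi(u)|\le e^{\eta\|u\|_1^2}$, then
\begin{equation}\label{e:harris}
|\EE_u\psi(u_n)-\rho(\psi)|\le C_\eta e^{-\gamma_\eta n}e^{\eta\|u\|_1^2}
\end{equation}
for some $C_\eta,\gamma_\eta>0$. We take $\eta_0$ small enough for these bounds to hold.
\end{lemma}

\begin{proof}
The moment bounds follow from It\^o's formula for the enstrophy, exactly as in \cite{HM06}, together with Jensen's inequality. The force only changes the constants.

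For $f=0$ and under Assumption~\ref{a:noise}, the velocity is strong Feller in $H^r$ for $r\in(\alpha-2,\alpha-1)$; see \cite{BBPS}, and \cite{FM,Fe} for earlier results. By parabolic smoothing it is strong Feller in $H^0$. Adding $f$ changes the transition kernel over a time $\ve$ by $O(\sqrt\ve)$ in total variation, so this property persists. A product of two strong Feller kernels is continuous in total variation \cite{DM}.

From any bounded subset of $H^1$, the velocity enters a given $L^2$ neighbourhood of zero after a fixed time, with probability bounded below. Bounded sets are therefore small, and Harris' theorem \cite{HM11} gives the uniqueness of $\rho$ and \eqref{e:harris}. Finally, $\rho$ has full support by controllability. If $\rho(A)=0$, the continuous function $u\mapsto\PP_u(u_1\in A)$ vanishes $\rho$-almost everywhere, and hence everywhere.
\end{proof}

\end{document}
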